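\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sing}{\mathrm{Sing}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}

\title{Ergodicity of the geodesic flow on rank one manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a smooth closed rank one manifold of nonpositive curvature, or more generally without focal points, of any dimension. We prove that the singular vectors of $M$ have Liouville measure zero and that its geodesic flow is ergodic and Bernoulli. The argument uses Pesin theory together with Fourier analysis in the fibers of the unit tangent bundle.
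\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\geq 2$. We write $(\varphi_t)_{t\in\R}$ for the geodesic flow on the unit tangent bundle $SM$ and $\mu$ for the Liouville probability measure. The metric has \emph{no focal points} if the norm of every nonzero Jacobi field with $J(0)=0$ has positive derivative for $t>0$. This holds whenever the sectional curvature is nonpositive.

The \emph{rank} of $v\in SM$ is the dimension of the space of parallel Jacobi fields along the geodesic $\gamma_v$. Vectors of rank one form the open set $\Reg$ of \emph{regular} vectors, and $\Sing$ denotes its complement. The manifold has \emph{rank one} if $\Reg\neq\emptyset$. A metric without focal points is Anosov exactly when $\Sing=\emptyset$ \cite{Eb}, and the flow is then ergodic \cite{An}.

A long-standing conjecture asserts that, in nonpositive curvature, one regular vector is enough for ergodicity; see \cite{BBE,BK,BM}. We prove it in all dimensions.

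\begin{theorem}\label{theorem:main}
Let $(M,g)$ be a smooth closed connected rank one manifold without focal points. Then $\mu(\Sing)=0$. With respect to $\mu$, the geodesic flow is ergodic and Bernoulli, and its Lyapunov exponents transverse to the flow are nonzero.
\end{theorem}

By the work of Pesin \cite{Pe}, Ballmann--Brin \cite{BB} and Burns \cite{Bu}, the flow of a nonpositively curved rank one manifold is ergodic \emph{on the regular set}. The problem is therefore to exclude a singular set of positive measure. This is immediate for analytic metrics, where $\Sing$ is a proper analytic subset, but for smooth metrics $\Sing$ could a priori resemble a fat Cantor set. For nonpositively curved surfaces, Wu \cite{Wu} excluded this under a finiteness assumption on the region of negative curvature, and ergodicity was recently established by Rodriguez Hertz, Rodriguez Hertz and Wu \cite{RRW}. In higher dimensions, Liu and Liu \cite{LL} gave a geometric criterion for $\Sing$ to be null. To our knowledge, the general case was open in every dimension $n\geq3$. The new difficulty there is that a singular geodesic is usually hyperbolic in some directions and flat in others, with no uniformity in either behavior.

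The rank rigidity theorem \cite{Ba,BS}, extended to manifolds without focal points in \cite{Wa}, turns Theorem \ref{theorem:main} into the following statement.

\begin{corollary}
Let $M$ be a smooth closed connected manifold without focal points, of dimension at least two. If its universal cover is neither a Riemannian product nor a symmetric space of higher rank, then its geodesic flow is Bernoulli.
\end{corollary}

Our starting point is the fiberwise Fourier analysis of flow-invariant distributions, which goes back to Guillemin--Kazhdan \cite{GK}. Guillarmou, Lefeuvre and Paternain \cite{GLP} used the abundance of such distributions to prove marked length spectrum rigidity for Anosov surfaces. We use the same recursion between Fourier modes in the opposite direction, to show that a certain invariant distribution in $L^2$ must be constant.

We do not address marked length spectrum rigidity in higher dimensions, except within a conformal class. There, Theorem \ref{theorem:main} supplies the input for Katok's argument \cite{Ka88}, which is also the last step of \cite{GLP}. Let $\mc{L}_g(c)$ be the least length of a loop in the free homotopy class $c$.

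\begin{corollary}\label{corollary:mls}
Let $g$ be a rank one metric of nonpositive curvature on $M$ and let $g'=e^{2f}g$ with $f\in C^\infty(M)$. If $\mc{L}_{g'}\geq\mc{L}_g$, then $\vol_{g'}(M)\geq\vol_g(M)$, with equality only if $f=0$.
\end{corollary}

\subsection{Strategy}

Suppose that the vectors of some rank $k\geq2$ have positive measure, and let $A$ be the support of the restriction of $\mu$ to them. A smooth function vanishing on $A$ vanishes there to infinite order. We can thus differentiate identities on $A$ as if $A$ were open.

Pesin theory shows that, near vectors of rank $k$, the set $A$ is invariant in the hyperbolic directions, and hence in the directions of their Lie brackets (Lemma \ref{lemma:saturation}). The horizontal directions missed by these brackets form a bundle $N$. The main geometric step (Proposition \ref{proposition:structure}) uses recurrence to show that $N$ behaves like a Euclidean factor to infinite order: it is parallel, and is annihilated by the curvature tensor and all its derivatives. We then show that this persists along all curves orthogonal to $N$, however long (Lemma \ref{lemma:lift}). If $N=0$, this forces $A$ to contain regular vectors, which is absurd.

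If $N\neq0$, we obtain an invariant subset of $\Sing$ of positive measure whose indicator function is annihilated by all commutators of horizontal derivatives. Mollifying it in the base at scale $\eps$ preserves the transport equation up to $O(\eps^\infty)$, although the metric need not be flat. Comparing $\eps^{-6}$ Fourier modes then shows that the function is invariant under parallel transport (Proposition \ref{proposition:parallel}). This contradicts the Berger--Simons theorem.

The use of holonomy comes from the proofs of rank rigidity \cite{Ba,EH}, and our recurrence arguments are in the spirit of \cite{BBE}. The device of mollifying an invariant function in the base before comparing its modes appears, as we recall it, in the work on triangular billiards \cite{OA}. For nonpositively curved surfaces, our proof essentially reduces to Proposition \ref{proposition:parallel}, and we claim no novelty over \cite{RRW} in that case. We use no result from either paper.

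\subsection{Organization of the paper}

Section \ref{section:tools} contains the preliminary material: Jacobi fields in \S\ref{ssection:jacobi}, supports of invariant sets in \S\ref{ssection:support}, Fourier analysis in \S\ref{ssection:fourier}, and the mollification argument in \S\ref{ssection:mollify}. Theorem \ref{theorem:main} and Corollary \ref{corollary:mls} are proved in Section \ref{section:proof}.

\section{Background and preliminary lemmas}\label{section:tools}

Throughout, $M$ is smooth, closed and connected, and has no focal points. ``Invariant'' means invariant under the geodesic flow, whose generator is $X$. A vector is \emph{recurrent} if it is recurrent in both time directions. Almost every vector is recurrent.

\subsection{Jacobi fields}\label{ssection:jacobi}

\subsubsection{General facts}
Let $\pi:SM\to M$ be the projection and let $D$ be the pullback of the Levi-Civita connection to $\pi^*TM$. A tangent vector at $v\in S_xM$ is a sum $e^H+f^V$ of a horizontal and a vertical lift, with $e\in T_xM$ and $f\perp v$. It corresponds to the Jacobi field with $J(0)=e$ and $J'(0)=f$. For vector fields $Y_i=e_i^H+f_i^V$ on $SM$,
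\begin{equation}\label{equation:bracket}
[Y_1,Y_2]=(D_{Y_1}e_2-D_{Y_2}e_1)^H+\big(D_{Y_1}f_2-D_{Y_2}f_1-R(e_1,e_2)v\big)^V.
\end{equation}

Let $P(v)\subset T_xM$ be the space of initial values of parallel Jacobi fields along $\gamma_v$. It contains $v$, and $\rank v=\dim P(v)$. We put $P_0(v):=P(v)\cap v^\perp$. We use the following classical facts; see \cite{Eb,Es}.
\begin{enumerate}[label=(J\arabic*)]
\item There are symmetric operators $U^s(v)\leq0\leq U^u(v)$ on $T_xM$, continuous in $v$, which solve $U'+U^2+R(\cdot,v)v=0$ along geodesics.
\item A Jacobi field is bounded for $t\geq0$ if and only if $J'=U^sJ$. It is then called \emph{stable}, and its norm is nonincreasing. The same holds for $U^u$ in negative time. Hence Jacobi fields bounded on $\R$ are parallel, both operators vanish on $P$, and $P=\ker(U^u-U^s)$.
\item For $e\perp v$, the number $\ip{(U^u-U^s)e}{e}$ is the infimum of the index form over compactly supported Lipschitz normal fields along $\gamma_v$ with value $e$ at time $0$.
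\item Distinct geodesic rays from a point of the universal cover diverge.
\end{enumerate}

\subsubsection{Stable curves}
A Lipschitz curve $w$ in $SM$, with projection $c$, is \emph{stable} if
\[
\dot w=\dot c^{\,H}+(U^s(w)\dot c)^V.
\]
We also call $w$ a \emph{stable lift} of $c$. By (J2), the curves $\varphi_t\circ w$ for $t\geq0$ are uniformly Lipschitz. By (J4), a stable lift is thus determined by $c$ and $w(0)$.

\begin{lemma}\label{lemma:limit}
Let $w$ be a stable curve on $[0,s_0]$, and let $t_j\to+\infty$ satisfy $\varphi_{t_j}w(0)\to w(0)$. A subsequence of $\varphi_{t_j}\circ w$ converges uniformly to a Lipschitz curve $w_\infty$ starting at $w(0)$, whose velocity lies almost everywhere in $P^H$.
\end{lemma}

\begin{proof}
A limit exists by the Arzel\`a--Ascoli theorem. For each $t\in\R$, the curve $\varphi_t\circ w_\infty$ is the limit of $\varphi_{t+t_j}\circ w$, so its Lipschitz constant is bounded independently of $t$. The Jacobi field given by $\dot w_\infty(s)$ is therefore bounded on $\R$, hence parallel.
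\end{proof}

We will combine this lemma with an elementary remark: a uniform limit of uniformly Lipschitz curves tangent to a continuous distribution is tangent to it.

\begin{lemma}\label{lemma:regular}
Let $A\subset SM$ be closed and invariant, and let $v\in A$. Suppose that every piecewise smooth curve from $\pi(v)$ has a stable lift in $A$ starting at $v$. Then $\Reg\subset A$.
\end{lemma}

\begin{proof}
For each $x\in M$, fix a curve from $\pi(v)$ to $x$ and let $y_x\in A$ be the endpoint of its lift. Recurrent regular vectors $w$ with $w\neq-y_{\pi(w)}$ are dense in $\Reg$, so it suffices to show that such a vector lies in $A$.

Continue the lift backwards along $\gamma=\gamma_w$. This gives a unit field $y(t)\in A$, for $t\leq0$, with $y'=U^s(y)\gamma'$. As $U^s$ is bounded and nonpositive, there is $C>0$ such that
\[
|y'|^2\leq -C\ip{U^s(y)\gamma'}{\gamma'}=-C\ip{y}{\gamma'}'.
\]
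Hence $y'\in L^2(-\infty,0)$ and $\ip{y}{\gamma'}\geq\ip{y(0)}{w}>-1$. Choose $t_j\to+\infty$ with $\varphi_{-t_j}w\to w$. A subsequence of $y(\cdot-t_j)$ converges to a parallel unit field $z$ along the whole of $\gamma$, with
\[
z(t)\in A,\qquad z\neq-\gamma',\qquad U^s(z)\gamma'=0.
\]

Fix $t$ and extend $\gamma'(t)$ to a parallel field $e$ along the geodesic of $z(t)$. The nonpositive function $\ip{U^se}{e}$ vanishes at time $0$, so its derivative does too. The Riccati equation then gives $\ip{R(z,\gamma')\gamma'}{z}=0$ at $t$. If $z^\perp$ is the normal part of $z$, the index form of $(1-|t|/T)_+z^\perp$ is therefore $2|z^\perp|^2/T$. By (J3) and (J2), $z^\perp(0)\in P(w)=\R w$. Thus $z^\perp=0$, and $w=z(0)\in A$.
\end{proof}

\subsection{Supports of invariant sets}\label{ssection:support}

Fix $k\geq1$ and an invariant measurable set $B\subset\{\rank=k\}$ with $\mu(B)>0$. The \emph{support} of $B$ is the closed invariant set $A:=\operatorname{supp}(\mu|_B)$. We put $A^\circ:=A\cap\{\rank=k\}$.

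\subsubsection{Calculus on the support}
Let $R_v(t)$ be the Jacobi operator along $\gamma_v$, transported back to $\pi(v)$. Suppose that $v_0$ has rank $k$. For large $T$, the operator $\int_{-T}^TR_v(t)^2\,dt$, which is smooth in $v$, has kernel $P(v_0)$ at $v_0$. Near $v_0$, its $k$ smallest eigenvalues define a smooth bundle $\widetilde P\supset P$. It follows that the rank is upper semicontinuous, that it is at least $k$ on $A$, and that $A^\circ$ is open in $A$. Moreover, $P=\widetilde P$ on $A$ near $v_0$.

We call a function, bundle or section on an open subset of $A$ \emph{smooth} if it is locally the restriction of a smooth one. Thus $P$ is smooth on $A^\circ$.

Every nonempty open subset of $A$ has positive measure. Hence a continuous function vanishing almost everywhere on $A$ vanishes on $A$. If the function is smooth, its differential vanishes at the Lebesgue density points of $A$, and so on all of $A$. Iterating, and working locally, we obtain the following principle.
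\begin{quote}
\emph{Smooth objects on open subsets of $A$ have well-defined Taylor series. An identity between them which holds almost everywhere holds everywhere, and may be differentiated in all directions of $SM$.}
\end{quote}

\subsubsection{Hyperbolic directions}
Over $\{\rank=k\}$ there is an invariant splitting
\[
T(SM)=\mc{C}\oplus\mc{E},\qquad \mc{C}:=P^H\oplus P_0^V,\qquad \mc{E}:=(P^\perp)^H\oplus(P^\perp)^V.
\]
Both bundles are smooth on $A^\circ$, and vectors of $\mc{C}$ grow at most linearly under the flow. By (J2), $\mc{E}=E^s\oplus E^u$, where $E^s$ and $E^u$ are the graphs of $U^s$ and $U^u$ over $P^\perp$. The next lemma is well known; compare \cite{BBE}.

\begin{lemma}\label{lemma:exponents}
At almost every vector of rank $k$, the Lyapunov exponents are negative on $E^s$ and positive on $E^u$.
\end{lemma}

\begin{proof}
Assume $k<n$, as otherwise $\mc{E}=0$. Let $f_T(v)\leq0$ be the maximum of $\log|J(T)|$ over stable fields with $J(0)\in P^\perp$ and $|J(0)|=1$. This is a subadditive cocycle. Suppose that $f_T/T\to0$ on an invariant set of positive measure. By Kingman's theorem, $f_T=0$ for all $T$ almost everywhere on this set. At such a vector, some nonzero stable field orthogonal to $P$ has constant norm on $[0,\infty)$. It is parallel there because $U^s\leq0$. We then have $k+1$ independent parallel Jacobi fields on $[0,\infty)$, and recurrence gives $\rank v>k$, a contradiction. Reversing time gives the claim for $E^u$.
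\end{proof}

We use Pesin theory in the following form \cite{BP,PS}. Through almost every $v$ of rank $k$ passes an immersed stable manifold $W(v)$ of dimension $n-k$, whose tangent vectors tend to zero under the forward flow. Up to a null set, these $v$ lie in countably many \emph{Pesin blocks}, on each of which the local stable manifolds are graphs of uniform size. Finally, by the Hopf argument and absolute continuity, for almost every $v\in B$, almost every point of $W(v)$ lies in $B\cap A$. In particular, $W(v)\subset A$.

We also use Bony's theorem \cite[\S2]{Bo}. In a chart, an \emph{exterior normal} of a closed set at one of its points is the normal of a ball touching the set there from outside. If some smooth vector fields are orthogonal to all exterior normals, then so are their iterated brackets, and the local flows of all these fields preserve the set.

\begin{lemma}\label{lemma:saturation}
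Near $v_0\in A^\circ$, let $Y_1,\dots,Y_r$ be iterated brackets of smooth vector fields whose values on $A$ lie in $\R X\oplus\mc{E}$. A curve near $v_0$ with velocity $\sum c_i(s)Y_i$, where the $c_i$ are bounded and measurable, stays in $A$ if it starts in $A$.
\end{lemma}

\begin{proof}
Let $\mc{U}$ be a neighborhood of $v_0$ on which $\widetilde P$ is defined. Take a typical $v\in B\cap\mc{U}$. The points of $W(v)\cap\mc{U}$ lie in $A$, so they have rank $k$. A Jacobi field tending to zero is stable and orthogonal to $P$. Hence the tangent space of $W(v)$ at these points is $E^s$.

We claim that every stable curve $w:[0,s_0)\to W(v)\cap\mc{U}$ from $v$, continuous for the topology of the leaf, has a limit in $W(v)$. Choose $t_j\to+\infty$ such that $\varphi_{t_j}v\to v$ within one Pesin block, and apply Lemma \ref{lemma:limit}. Near $v$, the curve $w_\infty$ is tangent to both $\mc{E}$ and $P^H$, so it is constant. For large $j$, the curve $\varphi_{t_j}\circ w$ therefore stays in a compact part of the local stable manifold of $\varphi_{t_j}v$. This proves the claim.

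Let $e$ be a smooth section of $\widetilde P^\perp$ and put $Y:=e^H+(U^se)^V$. By Peano's theorem and the claim, a typical $v\in B$ near $v_0$ lies on an integral curve of $Y$ contained in $A$, defined on an interval $[-s_1,s_1]$ independent of $v$. Passing to the limit, we find such a curve through every point of $A$ near $v_0$. Exterior normals of $A$ there are thus orthogonal to $E^s$, and likewise to $E^u$ and $X$. By Bony's theorem, the lemma holds for piecewise constant $c_i$. The general case follows by approximation, since $A$ is closed.
\end{proof}

\subsection{Fourier analysis on the unit tangent bundle}\label{ssection:fourier}

Every $u\in L^2(SM)$ is an orthogonal sum $\sum_{m\geq0}u_m$, where $u_m$ is a spherical harmonic of degree $m$ in each fiber. One has $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. If $Xu=0$, then
\begin{equation}\label{equation:recursion}
X_+u_m+X_-u_{m+2}=0,\qquad m\geq0,
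\end{equation}
in the sense of distributions.

Let $\nabla^Hf\in T_xM$ and $\nabla^Vf\in v^\perp$ be the horizontal and vertical gradients of $f$. Let $\nabla^\perp f$ be the part of $\nabla^Hf$ orthogonal to $v$. For smooth $f$ of degree $m$, the Pestov identity takes the form \cite[\S3]{PSU}
\begin{equation}\label{equation:pestov}
\begin{split}
(2m+n-1)\|X_+f\|^2={}&(2m+n-3)\|X_-f\|^2+\|\nabla^\perp f\|^2\\
&-\big(R(\nabla^Vf,v)v,\nabla^Vf\big)_{L^2}.
\end{split}
\end{equation}

\subsection{Invariant functions annihilated by the curvature}\label{ssection:mollify}

Let $FM$ be the bundle of orthonormal frames $p:\R^n\to T_xM$. Let $\mathbf{B}(e)$, for $e\in\R^n$, be its standard horizontal vector fields, and let $\Omega^*$, for $\Omega\in\mathfrak{so}(n)$, be its fundamental vertical fields. We lift functions from $SM$ by $p\mapsto pe_1$, so that $X=\mathbf{B}(e_1)$. The degrees $m$ correspond to distinct isotypic components for the right action of $O(n)$.

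A \emph{curvature endomorphism} is an endomorphism of $T_xM$ of the form
\[
\Omega=(\nabla^j_{f_1,\dots,f_j}R)(f,f'),\qquad j\geq0.
\]
If the arguments are constant in the frame, $\Omega$ becomes a function $FM\to\mathfrak{so}(n)$. Let $\mathfrak{M}$ be the $C^\infty(FM)$-module generated by all fields $\Omega^*$ and $\mathbf{B}(\Omega e)$, for such $\Omega$ and for $e\in\R^n$. It is invariant under $O(n)$. The structure equations give
\begin{gather*}
[\mathbf{B}(w),\mathbf{B}(e)]=-R(w,e)^*,\qquad [\mathbf{B}(w),\Omega^*]=(\nabla_w\Omega)^*-\mathbf{B}(\Omega w),\\
[\mathbf{B}(w),\mathbf{B}(\Omega e)]=\mathbf{B}((\nabla_w\Omega)e)-R(w,\Omega e)^*.
\end{gather*}
Thus bracketing with $\mathbf{B}(w)$ maps both $\mathbf{B}(e)$ and $\mathfrak{M}$ into $\mathfrak{M}$. The following proposition holds on any closed Riemannian manifold.

\begin{proposition}\label{proposition:parallel}
Let $u\in L^2(SM)$ satisfy $Xu=0$, and suppose that its lift to $FM$ is annihilated by $\mathfrak{M}$. Then $\nabla^Hu_m=0$ for all $m$.
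\end{proposition}

\begin{proof}
Each $u_m$ is a weighted average of right translates of $u$, so $\mathfrak{M}u_m=0$. Let $\Phi_w$ be the time-one map of $\mathbf{B}(w)$. It preserves the volume of $FM$. Fix a radial $\rho\in C_c^\infty(\R^n)$ with integral one, and put
\[
I_\eps f:=\int_{\R^n}\rho(w)\,f\circ\Phi_{\eps w}\,dw.
\]
This operator commutes with $O(n)$, so it acts on functions on $SM$ and preserves the degree. For small $\eps$, it acts on the bundle of spherical harmonics of degree $m$ by a smooth kernel. Hence $I_\eps u_m$ is smooth, and $I_\eps u_m\to u_m$ in $L^2$ as $\eps\to0$.

We first estimate commutators. The fields $T_i(w):=\int_0^1(\Phi_{sw})_*\mathbf{B}(e_i)\,ds$ satisfy
\begin{equation}\label{equation:T}
(T_i(\eps w)f)\circ\Phi_{\eps w}=\eps^{-1}\partial_{w_i}(f\circ\Phi_{\eps w}).
\end{equation}
For small $\eps$, they form a frame of $T(FM)$ together with the vertical fields. Let $Y_{\eps,w}$ be any family of vector fields, smooth in $(\eps,w)$ up to $\eps=0$. We expand it in this frame and integrate by parts in $w$. Vertical derivatives of $u_m$ have norm at most $C(1+m)\|u_m\|$, so
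\begin{equation}\label{equation:remainder}
\Big\|\int\rho(w)\,(Y_{\eps,w}u_m)\circ\Phi_{\eps w}\,dw\Big\|\leq C(\eps^{-1}+m)\|u_m\|,
\end{equation}
with $C$ independent of $m$ and $\eps$.

If $Y=\mathbf{B}(e)$ or $Y\in\mathfrak{M}$, Taylor's formula gives, for every $l$,
\[
(\Phi_{\eps w})_*Y=Y+\sum_{j=1}^{l-1}\frac{(-\eps)^j}{j!}\operatorname{ad}_{\mathbf{B}(w)}^jY+\eps^lY_{\eps,w}.
\]
The sum lies in $\mathfrak{M}$, so it annihilates $u_m$. The field $T_1(\eps w)$ has an expansion of the same kind, with leading term $X$. Using \eqref{equation:remainder}, and \eqref{equation:T} for the second estimate, we obtain uniformly for $m\leq\eps^{-6}+2$
\begin{align}
\|XI_\eps u_m-I_\eps Xu_m\|&=O(\eps^\infty),\label{equation:a}\\
\|XI_\eps u_m\|&\leq C\eps^{-1}\|u_m\|,\label{equation:b}\\
\|R(\nabla^VI_\eps u_m,v)v\|&=O(\eps^\infty).\label{equation:c}
\end{align}
For \eqref{equation:c}, we take $Y=[\mathbf{B}(e_1),\mathbf{B}(e_j)]\in\mathfrak{M}$. Up to sign, the functions $Yf$ are the components of $R(\nabla^Vf,v)v$.

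Now put $a_m:=\|X_+I_\eps u_m\|^2$. By \eqref{equation:recursion}, \eqref{equation:a} and \eqref{equation:b}, we have $\|X_-I_\eps u_{m+2}\|^2=a_m+O(\eps^\infty)$. Then \eqref{equation:pestov} and \eqref{equation:c} give
\[
(2m+n+3)\,a_{m+2}\geq(2m+n+1)\,a_m-O(\eps^\infty),\qquad m\leq\eps^{-6}.
\]
Since $(2m+n+1)^2\geq(2m+n-1)(2m+n+3)$, the numbers $c_m:=(2m+n-1)^{1/2}a_m$ satisfy $c_{m+2}\geq c_m-O(\eps^\infty)$. Fix $m_0$, and sum over the $m\in[m_0,\eps^{-6}]$ with the parity of $m_0$. By \eqref{equation:b}, for small $\eps$,
\[
C\eps^{-2}\|u\|^2\geq\sum_m a_m\geq C^{-1}\eps^{-3}c_{m_0}-O(\eps^\infty).
\]
Thus $a_{m_0}=O(\eps)$. Applying \eqref{equation:pestov} in degree $m_0$, and recalling that $X_-=0$ in degree zero, we get $\nabla^HI_\eps u_{m_0}\to0$ in $L^2$. Hence $\nabla^Hu_{m_0}=0$.
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}\label{section:proof}

Let $Z(x)\subset T_xM$ be the common kernel of all curvature endomorphisms at $x$.

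\begin{definition}
Let $N\subset T_xM$ be a subspace. A piecewise smooth curve from $x$ is \emph{$N$-orthogonal} if its velocity is everywhere orthogonal to the parallel translate of $N$. We call $N$ \emph{persistent} if its parallel translate along every $N$-orthogonal curve stays in $Z$. We let $\mc{F}\subset SM$ be the set of vectors orthogonal to some nonzero persistent subspace.
\end{definition}

Theorem \ref{theorem:main} rests on the following two propositions.

\begin{proposition}\label{proposition:null}
If $M$ has rank one, then $\mu(\mc{F})=0$.
\end{proposition}

\begin{proposition}\label{proposition:key}
Let $k\geq1$ and let $A$ be the support of an invariant set $B\subset\{\rank=k\}$ of positive measure. Then $\Reg\subset A$ or $\mu(\mc{F})>0$.
\end{proposition}

We prove the first in \S\ref{ssection:persistent}, and the second in \S\ref{ssection:structure} and \S\ref{ssection:complete}.

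\subsection{Persistent subspaces}\label{ssection:persistent}

\begin{proof}[Proof of Proposition \ref{proposition:null}]
For a subspace $N_0\subset\R^n$, let $K(N_0)$ be the set of frames $p$ such that $pN_0$ is persistent. Curves with prescribed velocity in a parallel frame depend continuously on the initial frame, so $K(N_0)$ is closed. It follows that $\mc{F}$ is compact. Its lift to $FM$ is the union of the $K(N_0)$ over all nonzero $N_0\perp e_1$.

The translate of a persistent subspace $N$ along an $N$-orthogonal curve is again persistent. Therefore $K(N_0)$ is preserved by the flow of any smooth field $\mathbf{B}(h)+\Omega^*$ for which $h$ has values in $N_0^\perp$ and $\Omega$ has values in $\mathfrak{so}(N_0^\perp)$. If $N_0\perp e_1$, this applies to $X$. On $K(N_0)$, every curvature endomorphism annihilates $N_0$ and, being skew, has range in $N_0^\perp$. So each $Y\in\mathfrak{M}$ agrees on $K(N_0)$ with a field of the above type, obtained by projecting its components. By uniqueness of integral curves, the flow of $Y$ preserves $K(N_0)$.

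Proposition \ref{proposition:parallel} thus applies to $u=\mathbf{1}_{\mc{F}}$, and every $u_m$ is invariant under parallel transport. Suppose that the restricted holonomy group is not transitive on the unit sphere. By the theorems of de Rham and Berger--Simons \cite{Si}, the universal cover is then a product or a symmetric space of higher rank, and no vector is regular. So the holonomy is transitive, and $u$ is almost everywhere constant.

Finally, a persistent subspace orthogonal to $v$ is contained in $P_0(v)$. Hence $\mc{F}$ misses the nonempty open set $\Reg$, and $u=0$ almost everywhere.
\end{proof}

\subsection{The directions missed by hyperbolicity}\label{ssection:structure}

Let $A$ be as in Proposition \ref{proposition:key}. For $v\in A^\circ$, let $\mc{A}(v)\subset T_v(SM)$ be the span of $X$, of $\mc{E}$, and of all iterated brackets of $X$ and smooth sections of $\mc{E}$. Let $\mc{N}(v)\subset T_v^*(SM)$ be its annihilator. Both are invariant.

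We write $(b,a)$, with $a\perp v$, for the covector $e^H+f^V\mapsto\ip be+\ip af$. It annihilates $\R X\oplus\mc{E}$ exactly when $a,b\in P_0$. In that case the flow transports it to $(b,a-tb)$, where we identify vectors along $\gamma_v$ by parallel transport. Define
\[
\nu(b,a):=(0,b),\qquad N(v):=\{b : (b,a)\in\mc{N}(v)\text{ for some }a\}\subset P_0(v).
\]
The flow acts on these covectors by $1-t\nu$. In particular it commutes with $\nu$, and $N$ is parallel along geodesics. Also,
\begin{equation}\label{equation:horizontal}
e^H\in\mc{A}(v)\iff e\perp N(v).
\end{equation}

Among the points of $A^\circ$ where $\dim\mc{A}$ is maximal, let $G$ be the set of those where $\dim N$ is maximal. By lower semicontinuity, $G$ is a nonempty invariant open subset of $A$, so $\mu(G)>0$. On $G$ the bundles $\mc{A}$, $\mc{N}$ and $N$ are smooth, and $\mc{A}$ is involutive.

\begin{lemma}\label{lemma:flat}
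On $A^\circ$, the bundle $P$ is parallel in the directions $P_0^V$. Moreover, $R(P,P)P=0$ and $P^H$ is involutive.
\end{lemma}

\begin{proof}
The $\mc{E}$-component of the Lie bracket defines a continuous invariant tensor $\Lambda^2\mc{C}\to\mc{E}$. Along return times of a recurrent vector, its values grow at most quadratically. By Lemma \ref{lemma:exponents}, at almost every point, each nonzero vector of $\mc{E}$ grows exponentially in some time direction. So the tensor vanishes, and $\mc{C}$ is involutive.

Let $p$ and $w$ be sections of $P_0$ and $P$. By \eqref{equation:bracket}, the horizontal part of $[p^V,w^H]$ is $D_{p^V}w$, which therefore lies in $P$. This is the first claim. We now differentiate $R(w,v)v=0$ twice in the directions $P_0^V$. Derivatives of sections of $P$ stay in $P$, so we obtain
\[
R(w,p)q+R(w,q)p=0,\qquad w,p,q\in P.
\]
Thus $R(w,p)q$ is alternating, and it vanishes by the Bianchi identity. The last claim follows from \eqref{equation:bracket}.
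\end{proof}

Since $\mc{A}$ is involutive on $G$, the Lie derivative $L_Y$ along a section $Y$ of $\mc{A}$ preserves sections of $\mc{N}$.

\begin{lemma}\label{lemma:nu}
On $G$ we have $\nu\mc{N}\subset\mc{N}$. For all smooth sections $Y$ of $\mc{A}$ and $\vartheta$ of $\mc{N}$, we have $L_Y(\nu\vartheta)=\nu L_Y\vartheta$.
\end{lemma}

\begin{proof}
Let $v\in G$ be recurrent. The Pl\"ucker coordinates of $(1-t\nu)\mc{N}(v)$ are polynomial in $t$, so this subspace has a limit $\mc{N}_\infty$ as $t\to+\infty$. The limit is fixed by the group $(1-t\nu)_{t\in\R}$, so $\nu\mc{N}_\infty\subset\mc{N}_\infty$. Along a sequence of return times, parallel transport converges to an isometry of $P_0(v)$. Its action on covectors commutes with $\nu$ and, by continuity of $\mc{N}$, takes $\mc{N}_\infty$ to $\mc{N}(v)$. This proves the first claim at recurrent points, hence on $G$.

The expression $L_Y(\nu\vartheta)-\nu L_Y\vartheta$ is linear over functions in both $Y$ and $\vartheta$. It thus defines a continuous invariant tensor $\mc{A}\otimes\mc{N}\to\mc{N}$. The flow and its inverse grow at most linearly on $\mc{N}$. For $Y\in E^s$ at a typical point, evaluating at return times $t_j\to+\infty$ bounds the value of the tensor by $Ct_j^2e^{-ct_j}$, with $c>0$. So the tensor vanishes on $E^s$, and likewise on $E^u$. It vanishes on $X$ because the flow commutes with $\nu$. Since $L_{[Y,Y']}=[L_Y,L_{Y'}]$, it vanishes on all of $\mc{A}$.
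\end{proof}

\begin{proposition}\label{proposition:structure}
On $G$, the bundle $N$ is parallel in all horizontal directions and in the directions $(P^\perp)^V$. Moreover, $N(v)\subset Z(\pi v)$.
\end{proposition}

\begin{proof}
At a point of $G$, the Taylor series of $\mc{A}$ is an involutive formal distribution. By the formal Frobenius theorem, $\mc{N}$ is spanned there by the differentials of formal power series $\phi$ annihilated by $\mc{A}$. Fix such a $\phi$ and set
\[
b:=\nabla^H\phi,\qquad a:=\nabla^V\phi,\qquad \alpha e:=D_{e^H}b,\qquad \beta f:=D_{f^V}b.
\]
Here $b$ and $a$ are formal sections of $N$ and $P_0$, and the sections $b$ obtained in this way span $N$.

Let $\theta:=\nu\,d\phi$, so that $\theta(e^H+f^V)=\ip bf$. By Lemma \ref{lemma:nu}, $\iota_Yd\theta=L_Y\theta=0$ for $Y$ in $\mc{A}$. By \eqref{equation:bracket},
\[
d\theta(Y_1,Y_2)=\ip{D_{Y_1}b}{f_2}-\ip{D_{Y_2}b}{f_1}+\ip{R(e_1,e_2)v}{b}.
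\]
We take first $Y_1=e^H$ with $e\perp N$, and then $Y_1=e^V$ with $e\in P^\perp$. Since $\ip bv=0$ gives $\ip{\alpha e}{v}=0$, we obtain
\begin{gather}
\alpha e=0,\qquad \ip{R(e,\cdot)v}{b}=0\qquad (e\perp N),\label{equation:one}\\
\operatorname{ran}\alpha\subset P,\qquad \ip{\beta e}{f}=\ip{\beta f}{e}\qquad(e\in P^\perp,\ f\perp v).\label{equation:two}
\end{gather}

\emph{Horizontal directions.} By \eqref{equation:bracket}, $\ip{\alpha e}{f}-\ip{\alpha f}{e}=-\ip{R(e,f)v}{a}$. This vanishes for $e,f\in P$ by Lemma \ref{lemma:flat}. As $\alpha$ annihilates $P^\perp$ and has range in $P$, it is symmetric. It annihilates $N^\perp$, so its range lies in $N$. Hence $N$ is parallel in horizontal directions.

\emph{Vertical directions.} We claim that $\beta e=0$ for $e\in P^\perp$. First, $\ip{\beta e}{v}=-\ip be=0$. Next, if $f\in P_0$, then $\beta f\in P$ by Lemma \ref{lemma:flat}, so $\ip{\beta e}{f}=0$ by \eqref{equation:two}.

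It remains to treat $f\in P^\perp$. For a section $w$ of $P$, the expression
\[
S_w(e,f):=\ip{D_{e^V}w}{f},\qquad e,f\in P^\perp,
\]
depends only on the value of $w$, and it defines a continuous tensor on $A^\circ$. We must show that $S_b=0$, and we may work at a recurrent vector $v$.

Transport $\phi$ along the orbit of $v$ by the flow, and extend it to $TM\setminus0$ as a homogeneous function of degree zero. We have $X\phi=0$ and $D_Xb=\alpha v=0$. We differentiate the first identity twice vertically and the second once. For parallel fields $e,f\in P^\perp$ along $\gamma_v$, this gives
\[
\frac{d}{dt}S_a(e,f)=-S_b(e,f)-S_b(f,e),\qquad \frac{d}{dt}S_b(e,f)=-\ip{\alpha e}{f}=0.
\]
By \eqref{equation:two}, $S_b$ is symmetric. So $\sigma:=S_b(e,f)$ is constant and $S_a(e,f)=C-2t\sigma$. On the other hand, $a=a_0-tb$ along the orbit, with $a_0$ parallel. Therefore
\[
S_{a_0}(e,f)=C-t\sigma.
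\]
The left-hand side is bounded along return times, so $\sigma=0$. This proves the claim, and $N$ is parallel in the directions $(P^\perp)^V$.

\emph{Curvature.} We have $\ip{R(e,f)v}{b}=0$ for all $e,f$: use \eqref{equation:one} if one of them is orthogonal to $N$, and Lemma \ref{lemma:flat} if both lie in $N$. Thus $R(v,b)=0$. Differentiating in the direction $e^V$, with $e\in P^\perp$, and using $\beta e=0$, we get
\[
R(e,b)=0,\qquad e\in P^\perp.
\]
Now let $p\in P$. If $f,f'\in P^\perp$, the Bianchi identity and the last equation give $\ip{R(p,b)f}{f'}=0$. If $f$ or $f'$ lies in $P$, the same holds by Lemma \ref{lemma:flat}. Hence $R(\cdot,b)=0$, or equivalently $R(\cdot,\cdot)N=0$, on $G$. We differentiate this identity repeatedly in horizontal directions. Since $N$ is parallel in these directions, we obtain $(\nabla^jR)(\cdot,\cdot)N=0$ for all $j$.
\end{proof}

\subsection{Completeness}\label{ssection:complete}

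Proposition \ref{proposition:structure} gives information only inside $G$, which is not closed. We now show that the curves we need do not leave $G$.

Put $F:=P\cap N^\perp$. By \eqref{equation:horizontal}, $F^H=P^H\cap\mc{A}$. This distribution on $G$ is smooth and involutive, and the local flows of its sections preserve $A$ by Lemma \ref{lemma:saturation}. The usual proof of the Frobenius theorem, in which a transversal is moved by the flows of a frame, therefore applies. It gives smooth charts of $SM$ in which $A$ is a union of plaques tangent to $F^H$.

Thus $G$ is partitioned into immersed \emph{leaves}, which we equip with the metric induced from $M$. The geodesic flow maps leaves isometrically onto leaves. By Fubini's theorem, a null set meets almost every leaf in a set of leafwise measure zero.

\begin{lemma}\label{lemma:complete}
The leaf through almost every $v\in G$ is complete.
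\end{lemma}

\begin{proof}
Let $\delta(v)\in(0,\infty]$ be the supremum of the radii of compact closed balls about $v$ in its leaf. This function is invariant. It is also lower semicontinuous on $G$. Indeed, let $r<\delta(v)$ and fix a compact neighborhood in $G$ of the ball of radius $r$ about $v$. By the Arzel\`a--Ascoli theorem, leafwise curves of length at most $r$ starting close enough to $v$ cannot leave this neighborhood.

For rational $r>0$, the set $B_r:=\{\delta\leq r\}$ is thus invariant and closed in $G$. Let $A_r\subset B_r$ be the intersection of its support with $G$, which is empty if $B_r$ is null. By Lemma \ref{lemma:saturation} applied to $B_r$, the set $A_r$ is a union of leaves. Almost every leaf meets each of the null sets $B_r\setminus A_r$ in a set of leafwise measure zero.

Suppose that such a leaf is incomplete. On it, $\delta$ is the distance to the boundary of the metric completion, so it is continuous and has infimum zero. For every $r$, the set $B_r$ then contains a nonempty open part of the leaf. The leaf therefore meets $A_r$, and so is contained in $A_r$. This gives $\delta=0$ on the leaf, a contradiction.
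\end{proof}

\begin{lemma}\label{lemma:lift}
Let $v\in G$ be recurrent and have a complete leaf. Every $N(v)$-orthogonal curve $c$ has a stable lift $w$ in $G$ starting at $v$, and $N(w(s))$ is the parallel translate of $N(v)$ along $c$.
\end{lemma}

\begin{proof}
The range of $U^s$ lies in $P^\perp$. For $e\perp N$, the vector $e^H+(U^se)^V$ therefore lies in $\mc{A}$. By Proposition \ref{proposition:structure}, $N$ is parallel in its direction.

We first show that a lift which has reached a point of $G$ can be continued. Extend $\mc{A}$ near that point by a basis of brackets, and extend $N$ smoothly. Let $h(s)$ be the components of $\dot c$ in a parallel frame. By Peano's theorem, there is a curve $w$, with a parallel frame $p$ along its projection, which solves the following equation: $\dot w$ is the orthogonal projection of $e^H+(U^se)^V$ onto $\mc{A}(w)$, where $e$ is the orthogonal projection of $p\,h(s)$ onto $N(w)^\perp$. By Lemma \ref{lemma:saturation}, $w$ stays in $G$ for a short time. There the projection onto $\mc{A}$ has no effect, and $N$ is parallel along $w$. So the projection onto $N^\perp$ has no effect either, and $w$ is a stable lift of $c$.

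Now suppose that the lift lies in $G$ on $[0,s_0)$. It is Lipschitz, so it has a limit $w(s_0)\in A$. Apply Lemma \ref{lemma:limit} to $w$. As long as $w_\infty$ stays in $G$, it is tangent to $P^H\cap\mc{A}=F^H$, and so lies in the leaf of $v$. This leaf is complete, so $w_\infty$ never leaves it, and $w_\infty(s_0)\in G$. As $G$ is open in $A$, we have $\varphi_{t_j}w(s_0)\in G$ for large $j$. By invariance, $w(s_0)\in G$. Hence the lift exists along all of $c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:key}]
By Lemma \ref{lemma:complete}, Lemma \ref{lemma:lift} applies to almost every $v\in G$. If $N=0$, every curve is $N(v)$-orthogonal, and Lemma \ref{lemma:regular} gives $\Reg\subset A$. If $N\neq0$, Lemma \ref{lemma:lift} and Proposition \ref{proposition:structure} show that $N(v)$ is persistent. Since $v\perp N(v)$, we get $v\in\mc{F}$. Hence $\mu(\mc{F})\geq\mu(G)>0$.
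\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
By Propositions \ref{proposition:null} and \ref{proposition:key}, the support of any invariant set of constant rank and positive measure contains $\Reg$. If the rank is at least two, this support lies in the closed set $\Sing$, which is impossible. Hence $\mu(\Sing)=0$. By Lemma \ref{lemma:exponents}, the exponents transverse to the flow are nonzero almost everywhere.

In nonpositive curvature, ergodicity now follows from \cite{BB,Bu}. The usual Hopf argument covers the general case, as follows. By Pesin's theorem \cite{BP}, $SM$ is, up to a null set, a countable union of ergodic components of positive measure. Let $B_1,B_2\subset\Reg$ be two of them. Take a density point $v_1$ of a Pesin block consisting of typical points of $B_1$. The support of $B_2$ contains $\Reg$, so there are typical points $v_2\in B_2$ arbitrarily close to $v_1$.

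By the claim in the proof of Lemma \ref{lemma:saturation}, $W(v_2)$ contains a disc about $v_2$, tangent to the continuous bundle $E^s$, whose size does not depend on $v_2$. If $v_2$ is close to $v_1$, this disc crosses transversally the local weak unstable manifolds of all points of the block near $v_1$. By absolute continuity, a subset of positive measure in the disc has the backward Birkhoff averages of $B_1$, for all continuous functions. Almost every point of the disc has those of $B_2$. So $B_1=B_2$, and the flow is ergodic.

Finally, an ergodic contact flow with nonzero transverse exponents is Bernoulli \cite{Ka94}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:mls}]
The measure $\mu$ is ergodic and carried by $\Reg$. By the closing lemma for regular vectors \cite{CS}, it is a weak limit of normalized measures on closed $g$-geodesics. Each of these geodesics is shortest in its free homotopy class, so the mean of $e^f$ along it is at least $1$. Hence $\int_Me^f\,d\!\vol_g\geq\vol_g(M)$. H\"older's inequality gives $\int_Me^{nf}\,d\!\vol_g\geq\vol_g(M)$, with equality only if $f=0$.
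\end{proof}

We end with a comment on the hypotheses.

\begin{remark}
Smoothness of the metric is used for the calculus of \S\ref{ssection:support} and for the Taylor expansions in Proposition \ref{proposition:parallel}. The absence of focal points makes bounded Jacobi fields parallel, which is why $P$ is smooth on $A^\circ$. We have no substitute for this if the metric is only assumed to have no conjugate points, and the proof does not cover that case.
\end{remark}

\end{document}
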